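\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks, bookmarks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newcommand{\vr}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\cs}{\mathfrak{C}}
\newcommand{\bl}{\mathfrak{S}}
\newcommand{\cont}{\mathfrak{c}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\iJ}{\mathcal{J}}
\newcommand{\iSS}{\mathcal{SS}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\cc}{\mathbf{c}}
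\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ave}{Ave}

\numberwithin{equation}{section}

\begin{document}

\title[Complemented subspaces of Schatten spaces]
{Complemented subspaces and operator ideals on Schatten spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $1 \leq p \leq \infty$, $p \neq 2$, and consider the Schatten space $\cs_p$
(for $p = \infty$, the space of compact operators). Can its complemented subspaces
be listed, up to isomorphism? We show that they cannot. There is a continuum of
isomorphism classes, already among the complemented subspaces with an unconditional
basis, and every $K_\sigma$ equivalence relation reduces to isomorphism between them.
Some of these subspaces are not isomorphic to their squares. Consequently,
$B(\cs_p)$ has $2^{\cont}$ closed ideals which contain all strictly singular operators,
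and all operators factoring through a commutative $L_p$ space.
The subspaces are built from expander graphs of large girth.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Let $X$ be a Banach space, and let $B(X)$ be the algebra of bounded operators on it.
A projection onto a complemented subspace of $X$ generates a closed ideal of $B(X)$.
This leads to two related questions. How many complemented subspaces does $X$ have,
up to isomorphism? And how many closed ideals of $B(X)$ lie above the strictly
singular operators? We answer both questions when $X$ is a Schatten space.

For $1 \leq p < \infty$, the \emph{Schatten space} $\cs_p$ consists of the compact operators
on $\ell_2$ whose singular values belong to $\ell_p$. The space of all compact operators
is denoted by $\cs_\infty$, and $\cs_p^n$ is the $n \times n$ version of $\cs_p$.
The block diagonal subspace $\bl_p = (\oplus_n \cs_p^n)_p$ is contractively complemented
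in $\cs_p$. Here and below, $(\oplus_n X_n)_\infty$ means the $c_0$-sum.
An operator is \emph{strictly singular} if it is not bounded below on any infinite
dimensional subspace. Such operators form a closed ideal $\iSS(X)$ of $B(X)$.
An operator \emph{factors through} $Z$ if it can be written as $ST$, where $T$ maps into
$Z$, and $S$ is defined on $Z$.

For the commutative relatives of $\bl_p$ and $\cs_p$, the first question has a short answer.
An infinite dimensional complemented subspace of $\ell_p$ or $c_0$ is isomorphic to the
whole space \cite{Pe}. For $1 < p < \infty$, $p \neq 2$, the space $(\oplus_n \ell_2)_p$
has four such subspaces, up to isomorphism \cite{Od}. Each of $(\oplus_n \ell_2^n)_1$ and
$(\oplus_n \ell_2^n)_\infty$ has two \cite{BCLT}. The space $L_p(0,1)$, $1 < p < \infty$,
$p \neq 2$, has uncountably many \cite{BRS}, but they all look alike locally: each is an
$\mathcal{L}_p$ space or a Hilbert space \cite{LR}.

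The problem of classifying the complemented subspaces of $\cs_p$ goes back to
J.~Arazy and J.~Lindenstrauss \cite{AL} (for $\cs_\infty$, see also \cite{Ro00}).
The standard examples make up a finite list: $\ell_2$, $\ell_p$, $\ell_p$-sums of Hilbert
spaces, $\bl_p$ and its rectangular version, $\cs_p$ itself, and direct sums of these.
Complemented subspaces of non-commutative $L_p$ spaces with new local \emph{operator space}
structures were constructed in \cite{JNO}. To our knowledge, it has not been
decided, for any $p \neq 2$, whether the number of Banach isomorphism classes of
complemented subspaces of $\cs_p$ is finite.

As for the ideals of $B(\cs_p)$, $1 \leq p < \infty$, the two ends of the lattice have been studied.
T.~Oikhberg and E.~Spinu \cite{OS} proved that the identity of $\ell_2$ or of $\ell_p$
factors through every operator on $\cs_p$ which is not strictly singular.
The operators preserving no copy of $\cs_p$ form the largest proper ideal \cite{HSY}.
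It is also known that $B(\cs_p)$ has $2^{\cont}$ closed ideals ($\cont$ is the cardinality
of the continuum), since this is true for the complemented subspace
$\ell_p \oplus \ell_2$ \cite{FSZ}. Those ideals come from commutative spaces, and
they consist of strictly singular operators. For the ideals of $B(L_p(0,1))$, see \cite{JS21}.

In this paper we show that, for every $p \in [1,\infty] \setminus \{2\}$, the complemented
subspaces of $\cs_p$, and even of $\bl_p$, admit no classification.

In Section \ref{s:graphs} we attach a finite dimensional space $X_p(G,b)$, with an
unconditional basis, to every graph $G$ and integer $b$. These spaces are uniformly
complemented in $\cs_p$ (Theorem \ref{t:compl}).

In Section \ref{s:Lq} we compare $X_q(G,b)$, $1 \leq q < 2$, with commutative $L_q$ spaces.
If $G$ has no short cycles, then the subspaces of $X_q(G,b)$ of small dimension embed into
$L_q$ with a universal constant (Theorem \ref{t:girth}). If $G$ is an expander, then
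$X_q(G,b)$ as a whole is far from the subspaces of $L_q$ (Theorem \ref{t:expander}).
The two properties are compatible, and so each member of a lacunary sequence of such spaces
is far from all the others.

Section \ref{s:main} contains the main results. We construct complemented subspaces $X_A$ of
$\bl_p$, indexed by infinite sets $A \subset \N$, so that $X_A$ is isomorphic to a complemented
subspace of $X_B$ if and only if $A \setminus B$ is finite. No $X_A$ is isomorphic to its square
(Theorem \ref{t:main}). We also show that isomorphism between complemented subspaces of
$\bl_p$ is at least as complicated as any $K_\sigma$ equivalence relation
(Theorem \ref{t:wild}). These conclusions pass to $L_p(\tau)$ for algebras of type $II_1$,
and Theorem \ref{t:main} has a version for $B(\ell_2)$ (Remark \ref{r:other}).

In Section \ref{s:ideals} we find $2^{\cont}$ closed ideals of $B(\cs_p)$, all containing
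$\iSS(\cs_p)$ and the operators factoring through commutative $L_p$ spaces
(Theorem \ref{t:ideals}). As $\cs_p$ is separable, the cardinalities $\cont$ and $2^{\cont}$
in our results are the largest possible.

Several ideas are borrowed. Combining a norm with a weighted $\ell_2$ norm is
H.~Rosenthal's device \cite{Ro70}. If this $\ell_2$ term is dropped and $G$ is complete bipartite,
our space becomes, up to a constant, the span of matrix units multiplied by independent signs.
For $q < 2$, these spans do not embed uniformly into $L_q$ \cite[Corollary 1.4]{HRS}
(see \cite{GH} for a recent application). The contrast between expanders and graphs without
short cycles is familiar in metric geometry \cite{Hu, MN}. Lacunary sums of finite dimensional
spaces were used in \cite{Fi} to obtain a space not isomorphic to its square, and in
\cite{Ma, Sz} to obtain spaces $X$ with unusual algebras $B(X)$.

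Throughout, scalars are complex, $p'$ is the exponent conjugate to $p$, and $C$ stands for an
absolute constant which may change from line to line. By a \emph{commutative $L_\infty$ space}
we mean any space whose dual is an $L_1(\mu)$, for instance $c_0$ or $C(K)$.
The symbol $\ave$ denotes the average over a finite set. The trace $\tr$ of an operator on a
finite dimensional space is normalized so that $\tr I = 1$. For non-commutative $L_p$ spaces
we refer to \cite{PX}.

\section{Complemented subspaces arising from graphs}\label{s:graphs}

Let $G = (V,E)$ be a finite simple graph, and let $b \in \N$. Write $E(v)$ for the set of edges
containing the vertex $v$, and $(\delta_e)_{e \in E}$ for the canonical basis of $\C^E$.
For $2 < p \leq \infty$, we define $X_p(G,b)$ as $\C^E$ with the norm
\begin{equation}\label{eq:Xp}
\|a\| = \max \Big\{ \big\| \big( \|a|_{E(v)}\|_2 \big)_{v \in V} \big\|_p , \
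 b^{1/p-1/2} \|a\|_2 \Big\} .
\end{equation}
For $1 \leq q < 2$, $X_q(G,b)$ is the dual of $X_{q'}(G,b)$ under the pairing
$\langle a, c \rangle = \sum_e a_e c_e$. Its norm is
\begin{equation}\label{eq:Xq}
\|a\| = \min \Big\{ \Big( \sum_{v \in V} \|a^v\|_2^q \Big)^{1/q} + b^{1/q-1/2} \|a^0\|_2 \Big\} .
\end{equation}
The minimum runs over all decompositions $a = a^0 + \sum_v a^v$ in which $a^v$ is supported
on $E(v)$. In both cases the basis $(\delta_e)$ is $1$-unconditional.

The goal of this section is:

\begin{theorem}\label{t:compl}
For every $p \in [1,\infty] \setminus \{2\}$ there is a constant $\kappa_p$ with the following
property. For any $G$ and $b$, there exist $N \in \N$ and operators
$J : X_p(G,b) \to \cs_p^N$ and $Q : \cs_p^N \to X_p(G,b)$, so that $QJ = I$ and
$\|J\| \|Q\| \leq \kappa_p$.
\end{theorem}

We first realize $X_p(G,b)$ in a group von Neumann algebra. Denote the canonical unitaries
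of $L(\Gamma)$ by $u(g)$, and the canonical trace by $\tau$. We need the following Khintchine
inequality. Suppose $2 < p \leq \infty$, $(g_i)$ are distinct generators of a free group, and
$(z_i)$ is a finite family of matrices, possibly rectangular, over a von Neumann algebra with a
finite trace. Then
\begin{equation}\label{eq:khin}
\Big\| \sum_i z_i \otimes u(g_i) \Big\|_p \leq \kappa \max \Big\{
 \Big\| \Big( \sum_i z_i z_i^* \Big)^{1/2} \Big\|_p ,
 \Big\| \Big( \sum_i z_i^* z_i \Big)^{1/2} \Big\|_p \Big\} ,
\end{equation}
where $\kappa$ depends only on $p$. For $p = \infty$ this is \cite[Proposition 1.1]{HP}.
For $p < \infty$ it follows from the inequality for random signs (\cite{LP}, see also \cite{PX}),
since any change of signs $u(g_i) \mapsto \pm u(g_i)$ extends to a trace preserving automorphism.

\begin{lemma}\label{l:free}
Suppose $2 < p \leq \infty$ and $q = p'$. There is a product $\Gamma$ of two finitely generated
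free groups with the following property. Equip $\mathcal{N} = M_b \otimes L(\Gamma)$ with the trace
$\sigma = \Tr \otimes \tau$, so that $\sigma(\one) = b$. Then $\mathcal{N}$ contains a family
$(x_e)_{e \in E}$, orthonormal in $L_2(\sigma)$, such that the map $J_0 a = \sum_e a_e x_e$ satisfies
$$
\|J_0 a\|_p \leq \kappa^2 \|a\|_{X_p(G,b)} \quad \text{and} \quad
\|J_0 a\|_q \leq 2 \|a\|_{X_q(G,b)} .
$$
\end{lemma}

\begin{proof}
Let $\F$ be free on the generators $g_{vj}$ ($v \in V$, $1 \leq j \leq b$), let $\F'$ be free on
the generators $h_e$ ($e \in E$), and set $\Gamma = \F \times \F'$. Let $w_v$ be the
$b \times 1$ column with entries $b^{-1/2} u(g_{vj})$. Then $w_v^* w_v = \one$, hence
$r_v = w_v w_v^*$ is a projection of trace $1$.

Given numbers $t_v \geq 0$, let $W$ be the matrix with columns $t_v w_v$. In terms of the
matrix units $m_{jv}$, we have $W = \sum_{j,v} b^{-1/2} t_v m_{jv} \otimes u(g_{vj})$.
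As $W W^* = \sum_v t_v^2 r_v$, \eqref{eq:khin} gives
\begin{equation}\label{eq:rosenthal}
\Big\| \Big( \sum_v t_v^2 r_v \Big)^{1/2} \Big\|_p \leq
 \kappa \max \big\{ b^{1/p-1/2} \|t\|_2 , \|t\|_p \big\} .
\end{equation}

Orient the edges arbitrarily, denote the endpoints of $e$ by $e_-$ and $e_+$, and set
$$
x_e = w_{e_-} w_{e_+}^* \otimes u(h_e) .
$$
Then $x_e x_e^* = r_{e_-}$, $x_e^* x_e = r_{e_+}$, and the family $(x_e)$ is orthonormal.
By \eqref{eq:khin}, $\|J_0 a\|_p$ is at most $\kappa$ times the larger of the two norms
$\|(\sum_e |a_e|^2 r_{e_\pm})^{1/2}\|_p$. Apply \eqref{eq:rosenthal} with
$t_v^2 = \sum_{e_\pm = v} |a_e|^2$. Since $t_v \leq \|a|_{E(v)}\|_2$ and $\|t\|_2 = \|a\|_2$,
this yields the first inequality.

For the second one, consider a decomposition $a = a^0 + \sum_v a^v$ as in \eqref{eq:Xq}.
By H\"older's Inequality, $\|J_0 a^0\|_q \leq b^{1/q-1/2} \|a^0\|_2$. Next suppose that, for each $v$,
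$c^v$ is supported on $\{e : e_- = v\}$. Then $J_0 c^v = r_v J_0 c^v$, hence
$\|J_0 c^v\|_1 \leq \|r_v\|_2 \|J_0 c^v\|_2 = \|c^v\|_2$. Thus, the inequality
$$
\Big\| \sum_v J_0 c^v \Big\|_s \leq \Big( \sum_v \|c^v\|_2^s \Big)^{1/s}
$$
holds for $s = 1$. It holds for $s = 2$ by orthogonality, and for $s = q$ by interpolation.
The same is true with $e_+$ instead of $e_-$. It remains to split each $a^v$ into its outgoing
and incoming parts.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:compl}]
By duality, we can assume that $p > 2$. Keep the notation of Lemma \ref{l:free}.
Since $\Gamma$ is residually finite, $(\mathcal{N},\sigma)$ embeds, preserving the trace, into a
tracial ultraproduct $\mathcal{B}/\mathcal{I}$. Here $\mathcal{B} = \prod_n M_{N_n}$, the algebra
$M_{N_n}$ carries the trace $\sigma_n$ with $\sigma_n(\one) = b$, and $\mathcal{I}$ is the ideal
of sequences whose $L_2$ norms tend to $0$ along an ultrafilter $\U$.

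Lift $J_0$ to a linear map $\tilde J : \C^E \to \mathcal{B}$. If $(k_\alpha)$ is an approximate unit
of $\mathcal{I}$, then $\|\tilde J(a) (\one - k_\alpha)\| \to \|J_0 a\|_\infty$. The convergence is
uniform on bounded subsets of $\C^E$, and $J_0$ is injective. Replacing $\tilde J$ by
$\tilde J( \cdot ) (\one - k_\alpha)$, we can therefore assume that
$\|\tilde J a\| \leq 2 \|J_0 a\|_\infty$ for every $a$.

Let $J_n : \C^E \to M_{N_n}$ be the coordinates of $\tilde J$. For $s < \infty$, we have
$\lim_\U \|J_n a\|_s = \|J_0 a\|_s$, again uniformly on bounded sets. Define
$Q_n : M_{N_n} \to \C^E$ by $Q_n y = \big( \sigma_n((J_n \delta_e)^* y) \big)_{e \in E}$.
As $(x_e)$ is orthonormal, $\lim_\U Q_n J_n = I$. So, for some $n$,
$$
\|J_n a\|_p \leq 2 \kappa^2 \|a\|_{X_p(G,b)} , \qquad \|J_n a\|_q \leq 3 \|a\|_{X_q(G,b)}
 \qquad (a \in \C^E) ,
$$
and $\|Q_n J_n - I\| \leq 1/2$ on $X_p(G,b)$. Moreover,
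$$
|\langle Q_n y, a \rangle| = |\sigma_n((J_n \overline{a})^* y)| \leq 3 \|a\|_{X_q(G,b)} \|y\|_p ,
$$
that is, $\|Q_n y\|_{X_p(G,b)} \leq 3 \|y\|_p$. Take $J = J_n$ and $Q = (Q_n J_n)^{-1} Q_n$, and note
that $L_p(\sigma_n)$ is isometric to $\cs_p^{N_n}$.
\end{proof}

\section{Graph spaces and commutative $L_q$ spaces}\label{s:Lq}

In this section $1 \leq q < 2$, and $\|a\|$ is the norm of $a$ in $X_q(G,b)$.

\subsection{Graphs without short cycles}

The main result of this subsection is:

\begin{theorem}\label{t:girth}
Suppose $G$ has no cycles of length at most $25^n b$. Then every subspace of $X_q(G,b)$ of
dimension at most $n$ is $48$-isomorphic to a subspace of $L_q(0,1)$.
\end{theorem}

An \emph{assignment} is a map $o : E \to V$ sending each edge to one of its endpoints.
Given $o$, define $\|a\|_o$ by \eqref{eq:Xq}, but with $a^v$ required to be supported on $o^{-1}(v)$.
Clearly $\|a\| \leq \|a\|_o$. The next lemma is a special case of the estimates for sums of
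independent random variables from \cite{JS89}. We include the short proof.

\begin{lemma}\label{l:assign}
For any assignment $o$, the space $(\C^E, \| \cdot \|_o)$ is $6$-isomorphic to a subspace of $L_q(0,1)$.
\end{lemma}

\begin{proof}
Take independent random variables $\xi_v$ ($v \in V$) and $\gamma_e$ ($e \in E$). The $\xi_v$ are
$\{0,1\}$-valued with mean $1/b$, and the $\gamma_e$ are complex Gaussian with $\|\gamma_e\|_q = 1$.
Set $Ra = b^{1/q} \sum_e a_e \xi_{o(e)} \gamma_e$, and $s_v = \|a|_{o^{-1}(v)}\|_2$. Then
$$
\|Ra\|_q^q = b \, \E \Big( \sum_v \xi_v s_v^2 \Big)^{q/2} .
$$
The function $t^{q/2}$ is subadditive and concave. Hence $\|Ra\|_q \leq \|s\|_q$ and
$\|Ra\|_q \leq b^{1/q-1/2} \|a\|_2$. By the triangle inequality, $\|Ra\|_q \leq \|a\|_o$.

For the converse, enumerate the vertices so that $s_1 \geq s_2 \geq \ldots$, adding zeros if necessary. Put
$$
\alpha_1 = \Big( \sum_{i \leq b} s_i^q \Big)^{1/q} , \qquad
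\alpha_2 = b^{1/q-1/2} \Big( \sum_{i > b} s_i^2 \Big)^{1/2} ,
$$
so that $\|a\|_o \leq \alpha_1 + \alpha_2$. For $i \leq b$, the probability that $\xi_i$ is the only
non-zero variable among $\xi_1, \ldots, \xi_b$ is $b^{-1}(1-1/b)^{b-1} \geq 1/(3b)$. Therefore,
$\alpha_1 \leq 3 \|Ra\|_q$.

Suppose $\alpha_2 > \alpha_1$. Let $Z = \sum_{i > b} \xi_i s_i^2$, and $m = \E Z = b^{-2/q} \alpha_2^2$.
Then $m \geq b^{-2/q} \alpha_1^2 \geq s_b^2$, hence $\E Z^2 \leq m^2 + s_b^2 m \leq 2 m^2$.
By H\"older's Inequality, $m \leq (\E Z^{1/2})^{2/3} (\E Z^2)^{1/3}$, and so
$$
\|Ra\|_q \geq b^{1/q} \, \E Z^{1/2} \geq b^{1/q} (m/2)^{1/2} = \alpha_2/\sqrt2 .
$$
In either case, $\|a\|_o \leq 6 \|Ra\|_q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:girth}]
Suppose $F \subset X_q(G,b)$, and $\dim F \leq n$. Choose a $1/2$-net in the unit sphere of $F$,
with at most $25^n$ elements.

For $a$ in the net, take an optimal decomposition in \eqref{eq:Xq}, and write
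$\alpha = (\sum_v \|a^v\|_2^q)^{1/q}$. Thus, $b^{1/q-1/2} \|a^0\|_2 = 1 - \alpha$.
Let $V_a$ consist of the $b$ vertices with the largest $\|a^v\|_2$ (all vertices, if $|V| < b$).
For $v \notin V_a$ we have $\|a^v\|_2 \leq b^{-1/q} \alpha$. Each edge has two endpoints, hence
$$
\Big\| \sum_{v \notin V_a} a^v \Big\|_2^2 \leq 2 \sum_{v \notin V_a} \|a^v\|_2^2 \leq
 2 (b^{-1/q} \alpha)^{2-q} \alpha^q = 2 b^{1-2/q} \alpha^2 .
$$
Consequently,
\begin{equation}\label{eq:sparse}
a = \tilde a + \sum_{v \in V_a} a^v , \quad \text{where} \quad
 b^{1/q-1/2} \|\tilde a\|_2 \leq 1 - \alpha + \sqrt2 \alpha \leq 2 .
\end{equation}

Let $V'$ be the union of the sets $V_a$. Since $|V'| \leq 25^n b$, the subgraph induced on $V'$ is
a forest. Choose a root in each of its components, and define an assignment $o$ as follows.
An edge of the forest goes to the endpoint nearer to the root. An edge with exactly one endpoint
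in $V'$ goes to that endpoint. The remaining edges are assigned arbitrarily.

If $v \in V'$ is a root, then $E(v) = o^{-1}(v)$. Otherwise, $E(v) \setminus o^{-1}(v)$ consists of the
single edge $f(v)$ joining $v$ to its parent, and these edges are distinct. Therefore, in
\eqref{eq:sparse},
$$
\sum_{v \in V_a} a^v = \sum_{v \in V_a} a^v|_{o^{-1}(v)} + \sum_v c_v \delta_{f(v)} ,
$$
where the last sum runs over the non-roots in $V_a$, and $|c_v| \leq \|a^v\|_2$.
The first sum on the right has $\| \cdot \|_o$ norm at most $\alpha$. So does the second, because
$\| \cdot \|_o \leq \| \cdot \|_q$. Thus, $\|a\|_o \leq 2 + 2 \alpha \leq 4$ on the net.
It follows that $\|a\| \leq \|a\|_o \leq 8 \|a\|$ for every $a \in F$. Now apply Lemma \ref{l:assign}.
\end{proof}

\subsection{Expanders}

Now suppose $G$ is regular, of degree $D$. Denote by $\lambda(G)$ the second largest eigenvalue of
its adjacency matrix, divided by $D$. Suppose $\lambda(G) \leq 1/b$. For $S \subset V$, decompose
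$\one_S$ into a constant and a function of mean zero. This gives the standard estimate
\begin{equation}\label{eq:mixing}
\frac{|\{e \in E : e \subset S\}|}{|E|} \leq \Big( \frac{|S|}{|V|} + \frac1b \Big) \frac{|S|}{|V|} .
\end{equation}

We test operators on the random vector
$$
y = \sum_{i=1}^b \vr_i \delta_{e_i} ,
$$
where the $e_i$ are uniformly distributed edges, the $\vr_i$ are random signs, and all these
variables are independent. For an operator $T$ from $X_q(G,b)$ to a Banach space, set
$$
\rho(T) = b^{-1/q} \, \E \|Ty\| .
$$
Then $\rho$ is subadditive, and $\rho(ST) \leq \|S\| \rho(T)$ whenever $S$ is defined on the range of $T$.

\begin{theorem}\label{t:expander}
Suppose $G$ is regular, and $\lambda(G) \leq 1/b$. Then every operator $T : X_q(G,b) \to L_q(\mu)$
satisfies $\rho(T) \leq C b^{-\beta} \|T\|$, where $\beta = (2-q)/16$.
\end{theorem}

\begin{proof}
Assume $\|T\| \leq 1$. Put $r = q/2$, $\theta = r(1-r)$, and $L = b^{1/4}$. Consider the functions
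$$
g_e = |T \delta_e|^2 , \qquad g_v = \ave_{e \in E(v)} g_e , \qquad
 g = \ave_{e \in E} g_e = \ave_{v \in V} g_v .
$$
By \eqref{eq:Xq}, for any choice of signs,
$$
\|\delta_e\| \leq 1 , \qquad \Big\| \sum_{e \in E(v)} \pm \delta_e \Big\| \leq D^{1/2} , \qquad
 \Big\| \sum_{e \in E} \pm \delta_e \Big\| \leq b^{1/q-1/2} |E|^{1/2} .
$$
Apply $T$ and average over the signs. The scalar Khintchine Inequality gives
\begin{equation}\label{eq:three}
\int g_e^r \leq 1 , \qquad \int g_v^r \leq C , \qquad \int g^r \leq C b^{1-r} .
\end{equation}

At each point of the measure space, divide the edges into three classes:
\begin{itemize}
\item $E^1$ consists of the edges with $g_e \leq b g/L$;
\item $E^2$ consists of the edges $e \notin E^1$ with $g_e > L g_v$ for some endpoint $v$ of $e$;
\item $E^3$ consists of all other edges.
\end{itemize}
By the concavity and subadditivity of $t^r$,
\begin{equation}\label{eq:split}
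\E \|Ty\|^q \leq \E \int \Big( \sum_{i=1}^b g_{e_i} \Big)^r \leq I_1 + b I_2 + b I_3 ,
\end{equation}
where
$$
I_1 = \int \Big( \frac{b}{|E|} \sum_{e \in E^1} g_e \Big)^r , \qquad
I_j = \int \frac{1}{|E|} \sum_{e \in E^j} g_e^r \quad (j = 2, 3) .
$$

To estimate $I_1$, let $h = \ave_{e \in E} g_e^r$, so that $\int h \leq 1$. For $e \in E^1$ we have
$g_e \leq (bg/L)^{1-r} g_e^r$. By H\"older's Inequality and \eqref{eq:three},
$$
I_1 \leq b^r (b/L)^{\theta} \int g^{r(1-r)} h^r \leq b^r (b/L)^{\theta} \Big( \int g^r \Big)^{1-r}
 \leq C b L^{-\theta} ,
$$
since $r + \theta + (1-r)^2 = 1$.

Next consider $I_2$. If $e \in E(v)$ and $g_e > L g_v$, then $g_v > 0$, and
$g_e^r \leq (L g_v)^{r-1} g_e$. The sum of $g_e^r$ over such edges is therefore at most
$D L^{r-1} g_v^r$. As $D |V| = 2 |E|$,
$$
I_2 \leq 2 L^{r-1} \int \ave_{v \in V} g_v^r \leq C L^{-\theta} .
$$

Expansion enters in the estimate of $I_3$. Fix a point of the measure space, and let
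$V_0 = \{v : g_v > b g/L^2\}$. By Markov's Inequality, $|V_0| \leq L^2 |V|/b$.
Set $\phi(v) = g_v^r$ for $v \in V_0$, and $\phi(v) = 0$ otherwise. If $e = \{v,w\} \in E^3$, then
$g_v, g_w \geq g_e/L > b g/L^2$. Hence $g_e^r \leq L^r \min\{\phi(v), \phi(w)\}$.
Apply \eqref{eq:mixing} to the sets $\{\phi > t\} \subset V_0$, and integrate over $t > 0$:
$$
\frac{1}{|E|} \sum_{e \in E^3} g_e^r \leq L^r \, \frac{L^2 + 1}{b} \ave_{v \in V} \phi(v)
 \leq 2 b^{-1/4} \ave_{v \in V} g_v^r .
$$
Thus, $I_3 \leq C b^{-1/4} \leq C L^{-\theta}$.

By \eqref{eq:split}, $\rho(T)^q \leq b^{-1} \E \|Ty\|^q \leq C b^{-\theta/4}$.
Finally, $\theta/(4q) = \beta$.
\end{proof}

The next lemma shows that $\rho$ is small on operators of small rank, and that it controls the trace.

\begin{lemma}\label{l:rho}
Suppose $G$ is regular.
\begin{enumerate}
\item
If $T$ is an operator on $X_q(G,b)$, with values in a space of dimension $n$, then
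$\rho(T) \leq n b^{3/2} |E|^{-1/2} \|T\|$.
\item
If $|V| \geq b^4$, and $U \in B(X_q(G,b))$, then $|\tr U| \leq 2 \rho(U) + 4 \|U\|/b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $p = q'$.

(1) An Auerbach basis of the target provides $\phi_1, \ldots, \phi_n \in X_p(G,b)$, of norm at most $\|T\|$,
so that $\|T \delta_e\| \leq \sum_i |\langle \delta_e, \phi_i \rangle|$. By \eqref{eq:Xp},
$\|\phi_i\|_2 \leq b^{1/2} \|T\|$. Hence
$\rho(T) \leq b \ave_e \|T \delta_e\| \leq n b^{3/2} |E|^{-1/2} \|T\|$.

(2) We have $\E \langle Uy, y \rangle = b \tr U$. If the edges $e_1, \ldots, e_b$ are pairwise disjoint,
then $\|y\|_{X_p(G,b)} \leq 2 b^{1/p}$ by \eqref{eq:Xp}. Two independent edges meet with probability at most
$2D/|E| = 4/|V|$. So disjointness fails with probability at most $2b^2/|V|$, and in that case we use
the bound $|\langle Uy, y \rangle| \leq 2 b^2 \|U\|$. Altogether,
$$
b |\tr U| \leq 2 b^{1/p} \, \E \|Uy\| + \frac{4 b^4}{|V|} \|U\| \leq 2 b \rho(U) + 4 \|U\| . \qedhere
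$$
\end{proof}

\section{Complemented subspaces of Schatten spaces}\label{s:main}

From now on, $p \in [1,\infty] \setminus \{2\}$, $q = \min\{p,p'\}$, and $\beta = (2-q)/16$.
We prove the following two theorems.

\begin{theorem}\label{t:main}
To every infinite set $A \subset \N$ one can assign a complemented subspace $X_A$ of $\bl_p$
(hence of $\cs_p$), with an unconditional basis, in such a way that:
\begin{enumerate}
\item
$X_A$ is isomorphic to a complemented subspace of $X_B$ if and only if $A \setminus B$ is finite.
\item
If $p < 2$, and $A \setminus B$ is infinite, then $X_A$ is not isomorphic to any subspace of $X_B$.
\item
The Cartesian powers $X_A^m$ $(m \in \N)$ are mutually non-isomorphic.
\end{enumerate}
In particular, $\cs_p$ has a continuum of mutually non-isomorphic complemented subspaces.
\end{theorem}

\begin{theorem}\label{t:wild}
To every $\alpha = (\alpha_n) \in \prod_{n \in \N} \{0, \ldots, n\}$ one can assign a complemented
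subspace $Y_\alpha$ of $\bl_p$, with an unconditional basis, so that $Y_\alpha$ is isomorphic to
$Y_{\alpha'}$ if and only if $\sup_n |\alpha_n - \alpha'_n| < \infty$.
\end{theorem}

\subsection{A lacunary sequence of graphs}

For every prime $\ell \equiv 1 \pmod 4$, there are arbitrarily large $(\ell+1)$-regular graphs $G$
with $\lambda(G) \leq 2 \sqrt{\ell}/(\ell+1)$, whose girth tends to infinity with their size \cite{LPS}.
So we can select, inductively, regular graphs $G_k = (V_k, E_k)$ of degree at least $2$, such that,
with $d_0 = 0$ and $d_k = |E_1| + \ldots + |E_k|$:
\begin{enumerate}
\item[(G1)] $\lambda(G_k) \leq 1/k$;
\item[(G2)] $|E_k| \geq |V_k| \geq k^5 (d_{k-1} + 1)^2$;
\item[(G3)] $G_k$ has no cycles of length at most $25^{d_{k-1}} k$.
\end{enumerate}
Call a sequence of integers $\bb = (b_k)$ \emph{admissible} if $1 \leq b_k \leq k$ for every $k$.
For such a sequence, set
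$$
X(\bb) = \big( \oplus_{j} X_p(G_j,b_j) \big)_p , \qquad
W_k(\bb) = \big( \oplus_{j \neq k} X_p(G_j,b_j) \big)_p .
$$
The space $X(\bb)$ has an unconditional basis. By Theorem \ref{t:compl}, we can view it as a
complemented subspace of $\bl_p$.

\begin{lemma}\label{l:key}
Suppose $1 \leq b \leq k$, and $\cc$ is admissible. Let $Z$ be $W_k(\cc)$, or a commutative $L_p$ space,
or a Hilbert space. Then any operators $T : X_p(G_k,b) \to Z$ and $S : Z \to X_p(G_k,b)$ satisfy
$$
|\tr (ST)| \leq C b^{-\beta} \|S\| \|T\| .
$$
For $p < 2$, it suffices for $S$ to be defined on the range of $T$.
\end{lemma}

\begin{proof}
Passing to adjoints if $p > 2$, we can assume that $p = q$. By (G2) and Lemma \ref{l:rho}(2),
$|\tr (ST)| \leq 2 \|S\| \rho(T) + 4 \|S\| \|T\|/b$. So it is enough to show that
$\rho(T) \leq C b^{-\beta} \|T\|$. If $Z$ is an $L_q$ space, this follows from (G1) and
Theorem \ref{t:expander}. The same applies to Hilbert spaces, whose finite dimensional subspaces
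embed isometrically into $L_q(0,1)$.

Now let $Z = W_k(\cc)$. Write $T = T_- + T_+$, where $T_-$ and $T_+$ take values in the sum of the
summands with $j < k$ and $j > k$, respectively. By Lemma \ref{l:rho}(1) and (G2),
$$
\rho(T_-) \leq d_{k-1} k^{3/2} |E_k|^{-1/2} \|T\| \leq \|T\|/k \leq b^{-\beta} \|T\| .
$$
For $j > k$, let $F_j$ be the projection of the range of $T_+$ to $X_q(G_j,c_j)$. Then
$\dim F_j \leq |E_k| \leq d_{j-1}$. By (G3) and Theorem \ref{t:girth}, each $F_j$ is $48$-isomorphic to a
subspace of $L_q(0,1)$. The same is then true for $(\oplus_{j > k} F_j)_q$, which contains the range
of $T_+$. By Theorem \ref{t:expander}, $\rho(T_+) \leq C b^{-\beta} \|T\|$.
\end{proof}

\subsection{Asymptotic traces}

Let $X$ be the space $X(\bb)$ with $b_k = k$. Write $X_k = X_p(G_k,k)$, let $P_k$ be the coordinate
projection from $X$ onto $X_k$, and let $W_k = \ker P_k$. For $A \subset \N$, define
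$$
X_A = \big( \oplus_{k \in A} X_k \big)_p \subset X .
$$
For $T \in B(X)$, set $t_k(T) = \tr (P_k T|_{X_k})$. An operator on $X_A$ is extended to $X$ by $0$
on the remaining summands.

\begin{proposition}\label{p:trace}
The functionals $t_k$ have the following properties.
\begin{enumerate}
\item
For any $S, T \in B(X)$, $\lim_k \big( t_k(ST) - t_k(TS) \big) = 0$.
\item
If $T \in B(X)$ factors through a commutative $L_p$ space, then $\lim_k t_k(T) = 0$.
\item
If $T \in B(X)$ factors through $X_A$, then $t_k(T) \to 0$ as $k \to \infty$ outside of $A$.
\end{enumerate}
\end{proposition}

\begin{proof}
Parts (2) and (3) follow from Lemma \ref{l:key}, since $X_A$ is contractively complemented in $W_k$
for $k \notin A$. For (1), write
$$
t_k(ST) = \tr \big( P_k S P_k T|_{X_k} \big) + \tr \big( P_k S (I - P_k) T|_{X_k} \big) .
$$
The first term is symmetric in $S$ and $T$. The operator in the second term factors through $W_k$.
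By Lemma \ref{l:key}, this term is at most $C k^{-\beta} \|S\| \|T\|$ in modulus.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
(1) Suppose $X_A$ is isomorphic to a complemented subspace of $X_B$. Then $I_{X_A}$ factors through
$X_B$. As $t_k(I_{X_A}) = 1$ for $k \in A$, Proposition \ref{p:trace}(3) shows that $A \setminus B$ is finite.

Conversely, suppose $A \setminus B$ is finite. Then $X_A$ is the direct sum of $X_{A \cap B}$ and a finite
dimensional space. Picking one basis vector from each summand, we see that $X_{A \cap B}$ contains a
complemented copy of $\ell_p$ (of $c_0$, if $p = \infty$). Hence $X_A$ is isomorphic to $X_{A \cap B}$,
which is complemented in $X_B$.

(2) Suppose $p < 2$, and $T : X_A \to X_B$ is an isomorphic embedding. For $k \in A \setminus B$, apply
Lemma \ref{l:key} to $T|_{X_k} : X_k \to W_k$ and its inverse. We obtain
$1 \leq C k^{-\beta} \|T\| \|T^{-1}\|$, so $A \setminus B$ is finite.

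(3) Suppose $T : X_A^m \to X_A^n$ is an isomorphism, with inverse $S$. Represent $T$ and $S$ by matrices
$(T_{ij})$ and $(S_{ji})$ of operators on $X_A$. Then
$$
\sum_{i,j} S_{ji} T_{ij} = m I_{X_A} , \qquad \sum_{i,j} T_{ij} S_{ji} = n I_{X_A} .
$$
Apply $t_k$, and let $k \to \infty$ in $A$. By Proposition \ref{p:trace}(1), $m = n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:wild}]
We begin with two observations on admissible sequences $\bb$ and $\cc$.

First, if the ratios $b_k/c_k$ are bounded above and below, then the formal identity is an isomorphism
between $X(\bb)$ and $X(\cc)$. This is clear from \eqref{eq:Xp} and \eqref{eq:Xq}.

Second, if $X(\bb)$ and $X(\cc)$ are isomorphic, then $(b_k)$ is bounded on the set $\{k : c_k = 1\}$.
Indeed, by \eqref{eq:Xp}, $X_p(G_k,1)$ is $\sqrt2$-isomorphic to a Hilbert space. So, if $c_k = 1$, the
identity of $X_p(G_k,b_k)$ is a sum of two operators, one factoring through a Hilbert space, and the other
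through $W_k(\cc)$. The norms of the factors are bounded independently of $k$. By Lemma \ref{l:key},
$b_k^{-\beta}$ is bounded away from $0$ for such $k$.

Now choose distinct integers $k(n,i) \geq 2^n$, for $n \in \N$ and $0 \leq i \leq n$. Given $\alpha$, define
an admissible sequence $\bb^\alpha$ by
$$
b^\alpha_{k(n,i)} = 2^{\max\{\alpha_n - i, 0\}} ,
$$
with all other terms equal to $1$. Let $Y_\alpha = X(\bb^\alpha)$. If $\sup_n |\alpha_n - \alpha'_n| < \infty$,
then $Y_\alpha$ and $Y_{\alpha'}$ are isomorphic, by the first observation. Otherwise, we can assume that
$\sup_n (\alpha_n - \alpha'_n) = \infty$. For $k = k(n,\alpha'_n)$ we have $b^{\alpha'}_k = 1$, while
$b^\alpha_k \geq 2^{\alpha_n - \alpha'_n}$. By the second observation, $Y_\alpha$ and $Y_{\alpha'}$ are not
isomorphic.
\end{proof}

\begin{remark}\label{r:borel}
The norm of a finitely supported vector in $Y_\alpha$ depends on finitely many coordinates of $\alpha$.
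So $\alpha \mapsto Y_\alpha$ is a Borel map into the standard space of separable Banach spaces.
Every $K_\sigma$ equivalence relation is Borel reducible to the relation
$\sup_n |\alpha_n - \alpha'_n| < \infty$ \cite{Rs}. One of them, eventual equality of real sequences,
is not Borel reducible to the orbit relation of any Borel action of a Polish group \cite{KL}.
Thus, no such orbits (in particular, no real numbers or countable structures) can serve as complete
Borel invariants for the complemented subspaces of $\cs_p$.
\end{remark}

\begin{remark}\label{r:other}
Suppose $p < \infty$, and $\tau$ is a faithful normal finite trace on a von Neumann algebra of type $II_1$.
Place copies of the algebras $M_n$ in mutually orthogonal corners, and use the conditional expectation
onto their sum. This shows that $\bl_p$ is complemented in $L_p(\tau)$, and so Theorems \ref{t:main}
and \ref{t:wild} apply to $L_p(\tau)$.

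For $p = \infty$, we can also replace $c_0$-sums by $\ell_\infty$-sums, and obtain complemented subspaces
of $B(\ell_2)$. Lemma \ref{l:key} remains valid. Indeed, the dual of $\ell_\infty$-sum of the spaces
$X_\infty(G_j,c_j)$, $j > k$, is the bidual of the $\ell_1$-sum of the spaces $X_1(G_j,c_j)$, and so is
finitely representable in the latter sum. Hence parts (1) and (3) of Theorem \ref{t:main} hold for
$B(\ell_2)$ as well.
\end{remark}

\section{Closed ideals of operators on $\cs_p$}\label{s:ideals}

Identify $X$ with a complemented subspace of $\cs_p$, and fix a projection onto it. For $A \subset \N$,
let $P_A \in B(\cs_p)$ be its composition with the coordinate projection onto $X_A$.
By an \emph{ideal of sets} we mean a family $\A$ of subsets of $\N$ which contains all finite sets, and is
stable under taking subsets and finite unions. Given such a family, let $\iJ_\A$ be the closed ideal of
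$B(\cs_p)$ generated by:
\begin{itemize}
\item the strictly singular operators;
\item the operators factoring through commutative $L_p$ spaces;
\item the projections $P_A$, with $A \in \A$.
\end{itemize}

\begin{theorem}\label{t:ideals}
Suppose $1 \leq p \leq \infty$, $p \neq 2$, and $\A$, $\A'$ are ideals of sets. Then
$\iJ_\A \subset \iJ_{\A'}$ if and only if $\A \subset \A'$. Consequently, $B(\cs_p)$ has exactly
$2^{\cont}$ closed ideals containing both $\iSS(\cs_p)$ and all operators factoring through
commutative $L_p$ spaces.
\end{theorem}

\begin{proof}
For the first statement, it suffices to show that $P_B \in \iJ_\A$ implies $B \in \A$.
We can assume that $B$ is infinite. Approximate $P_B$ by an element of the algebraic ideal with the same
generators, and compress to $X_B$. We obtain $A \in \A$ and $R, S \in B(X_B)$, so that
$\|I - R - S\| < 1$, $S$ is strictly singular, and $R$ is a finite sum of operators factoring through $X_A$
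or through a commutative $L_p$ space.

The operator $R + S$ is invertible. Strictly singular perturbations of Fredholm operators are Fredholm
\cite[Proposition 2.c.10]{LT}, hence $R$ is Fredholm. So we can write $I_{X_B} = R' R + F$, where
$R' \in B(X_B)$, and $F$ has finite rank. In particular, $F$ factors through $\ell_p^n$, for some $n$.
By Proposition \ref{p:trace}(2,3), $t_k(I_{X_B}) \to 0$ as $k \to \infty$ outside of $A$.
But $t_k(I_{X_B}) = 1$ for $k \in B$. Therefore, $B \setminus A$ is finite, and $B \in \A$.

There are $2^{\cont}$ ideals of sets, for instance the complements of the free ultrafilters on $\N$.
On the other hand, $B(\cs_p)$ has cardinality $\cont$, and so has only $2^{\cont}$ subsets.
\end{proof}

All the complemented subspaces constructed here have unconditional bases. We do not know how much
structure a general one must have.

\begin{question}
Suppose $p \neq 2$, and $Y$ is a complemented subspace of $\cs_p$ which contains no complemented
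copy of $\bl_p$. Must $Y$ have an unconditional basis?
\end{question}

\end{document}
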